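\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[margin=1in]{geometry}

\newcommand{\dbar}{\overline{\partial}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Dom}{\operatorname{Dom}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Subellipticity is necessary for H\"older and $L^p$ regularity gain of the $\dbar$ equation in $\C^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Let $\Omega\subset\C^n$ be a bounded pseudoconvex domain with Lipschitz boundary near $w_0$. We prove that if the $\dbar$-equation for $(0,q)$-forms can be solved near $w_0$ with a gain of $\epsilon$ derivatives, in H\"older or in $L^p$ norms, then the subelliptic estimate of order $\epsilon$ holds at $w_0$ up to a logarithmic factor. Moreover $\epsilon\le 1/\eta$ whenever a $q$-dimensional variety, singular or not, has order of contact $\eta$ at $w_0$. For smooth boundaries and $q=1$, the H\"older gain is therefore at most the reciprocal of the D'Angelo type, in every dimension.
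\end{abstract}

\section{Introduction}\label{sec1}

Let $\Omega$ be a bounded pseudoconvex domain in $\C^n$, let $w_0\in b\Omega$, and let $\alpha$ be a $\dbar$-closed $(0,q)$-form on $\Omega$. We ask how much smoother than $\alpha$ a solution of $\dbar u=\alpha$ can be made near $w_0$.

In $L^2$ the answer is governed by the subelliptic estimate of order $\epsilon$,
\begin{equation}\label{sub}
\|u\|_{H^\epsilon(\Omega)}\le C\bigl(\|\dbar u\|+\|\dbar^*u\|+\|u\|\bigr),
\end{equation}
for $(0,q)$-forms $u\in\Dom(\dbar)\cap\Dom(\dbar^*)$ supported near $w_0$. Here $\|\cdot\|$ is the $L^2$ norm. On strongly pseudoconvex domains the gain is $\frac12$, both in $L^2$ and in H\"older norms \cite{FoK,GS}. H\"older estimates with a gain are also known on domains of finite type in $\C^2$ \cite{FK} and on convex domains of finite type \cite{DFF}.

Upper bounds for the gain come from complex varieties close to the boundary. If $\Omega$ has a smooth defining function $\rho$, the type of D'Angelo \cite{DA} is
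\[
T_\Omega(w_0)=\sup_\gamma\frac{\ord(\rho\circ\gamma)}{\ord(\gamma-w_0)},
\]
where $\gamma$ runs over the nonconstant holomorphic curves with $\gamma(0)=w_0$. Allowing only curves with $\gamma'(0)\ne0$ gives the regular type $T^{reg}_\Omega(w_0)\le T_\Omega(w_0)$. Catlin \cite{C1} proved that \eqref{sub} for $q=1$ forces $\epsilon\le1/T_\Omega(w_0)$. He also gave bounds in every degree in terms of families of complex manifolds.

For H\"older estimates on $(0,1)$-forms the known bounds are more limited. Krantz \cite{Kr} bounded the gain by the reciprocal of the Bloom--Graham type. McNeal \cite{M1} obtained $\epsilon\le1/T_\Omega(w_0)$ under a hypothesis requiring a holomorphic support function. Without a support function, You \cite{Y} proved $\epsilon\le 1/T^{reg}_\Omega(w_0)$ in $\C^3$, and Cho and You \cite{CY} proved this in $\C^n$ when the Levi form has one degenerate eigenvalue.

We remove these restrictions and prove a stronger statement: the H\"older gain never exceeds the subelliptic gain. Write $\Delta_yu=u(\cdot+y)-u$. For $1\le p\le\infty$ let $\Lambda^0_p=L^p(\C^n)$, with norm $\|\cdot\|_{(0)}$. For $t>0$ let $\Lambda^t_p$ be the space of functions on $\C^n$ with finite norm
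\[
\|u\|_{(t)}=\|u\|_{(0)}+\sup_{y\ne0}|y|^{-t}\|\Delta^m_yu\|_{(0)}.
\]
Here $m>t$ is an integer, and different choices of $m$ give equivalent norms \cite[\S2.5.12]{T}. Thus $\Lambda^t_\infty$ is the H\"older--Zygmund space. Norms of forms are taken coefficientwise.

\begin{thm}\label{main}
Let $\Omega\subset\C^n$ be a bounded pseudoconvex domain whose boundary is Lipschitz near $w_0\in b\Omega$. Let $1\le q\le n-1$, $1\le p\le\infty$, $s\ge0$ and $0<\epsilon\le1$. Assume:
\begin{itemize}
\item[\rm(G)] For every $(0,q)$-form $\alpha\in\Lambda^s_p$ with $\dbar\alpha=0$ in $\Omega$, there are a neighborhood $W$ of $w_0$ and a $(0,q-1)$-form $u\in\Lambda_p^{s+\epsilon}$ with $\dbar u=\alpha$ in $\Omega\cap W$.
\end{itemize}
Then the following hold.
\begin{enumerate}[\normalfont(i)]
\item There are a neighborhood $U$ of $w_0$ and constants $C,K$ such that every $(0,q)$-form $u\in\Dom(\dbar)\cap\Dom(\dbar^*)$ which vanishes outside a compact subset of $U$ satisfies, after extension by zero to $\C^n$,
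\begin{equation}\label{logsub}
\|\Delta_yu\|\le C|y|^\epsilon\Bigl(\log\frac1{|y|}\Bigr)^K\bigl(\|\dbar u\|+\|\dbar^*u\|+\|u\|\bigr),\qquad 0<|y|<\tfrac12 .
\end{equation}
In particular, the subelliptic estimate \eqref{sub} holds at $w_0$ with every order $\epsilon'<\epsilon$.
\item Let $\eta>0$, $z_j\to w_0$ and $t_j\to0^+$. Let $V_j$ be a closed analytic subset of the ball $B(z_j,t_j)$, of pure dimension $q$, with $z_j\in V_j$. If $\dist(z,b\Omega)\le C_0t_j^\eta$ for all $j$ and all $z\in V_j$, then $\epsilon\le1/\eta$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor1}
Suppose also that $b\Omega$ is smooth near $w_0$. If $|\rho(z)|\le C|z-w_0|^\eta$ on a germ of a $q$-dimensional analytic variety at $w_0$, then $\epsilon\le1/\eta$. In particular, if $q=1$ then $\epsilon\le1/T_\Omega(w_0)$.
\end{cor}

\begin{cor}\label{cor2}
Let $\Omega$ be smoothly bounded and pseudoconvex, $w_0\in b\Omega$, and $1\le q\le n-1$. The supremum of those $\epsilon\in(0,1]$ for which {\rm(G)} holds for some $p$ and $s$ equals the supremum of those for which \eqref{sub} holds. (The supremum of the empty set is taken to be $0$.)
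\end{cor}

\begin{rem}\
\begin{enumerate}[\normalfont i)]
\item Bounded functions and H\"older functions extend to $\C^n$. Hence the theorem of \cite{Y} is the case $n=3$, $q=1$, $p=\infty$, $s=0$ of Corollary \ref{cor1}, for a smooth curve.
\item For every $\theta>0$ the Sobolev spaces satisfy $\Lambda_p^{s+\theta}\subset H^{s,p}\subset\Lambda^s_p$. So a gain of $\epsilon$ in the Sobolev scale also implies (ii), and \eqref{sub} with every order below $\epsilon$.
\item The bound $1/T_\Omega(w_0)$ is attained on convex domains of finite type, at points of maximal type \cite{DFF}. There is no general converse in H\"older norms: Du \cite{Du} has found domains of finite type on which a bounded closed $(0,1)$-form has no bounded solution.
\item We do not decide whether (G) implies \eqref{sub} with order exactly $\epsilon$. The logarithm in \eqref{logsub} causes no loss in (ii) or in the corollaries.
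\end{enumerate}
\end{rem}

The proof in \cite{Y} needs a bounded holomorphic function with a large normal derivative, taken from Catlin's work in $\C^2$ \cite{C3}. We use instead a function that may be too large by a fixed power of $1/\delta$, where $\delta$ is the distance to the boundary. We overcome this loss by applying (G) about $\log(1/\delta)$ times in succession. This takes the place of the high order derivatives with which Catlin \cite{C1} absorbs a similar loss in $L^2$. Section \ref{sec2} fixes coordinates and collects the tools. Section \ref{sec3} carries out the iteration and obtains a small holomorphic function with a prescribed jet. In Section \ref{sec4} these functions give lower bounds for the Hessians of certain Gram determinants in a Bergman space, and hence bounded weights with large Hessian. Section \ref{sec5} proves Theorem \ref{main} and its corollaries.

The passage from weights to estimates is due to Catlin \cite{C2} and, on nonsmooth domains, to Straube \cite{St}. Sarkar \cite{Sa} gives a version with logarithms and zero extensions. The simplest of our Gram determinants is a Bergman kernel on the diagonal. Lower bounds for the Bergman metric were derived from $L^2$ estimates on $(0,1)$-forms by McNeal \cite{M2} and by Khanh and Zampieri \cite{KZ}, and the kernel is used to build weights on $\C$-convex domains in \cite{Sa}.

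\section{Special coordinates and preliminary estimates}\label{sec2}

From now on we assume the hypotheses of Theorem \ref{main}, with $w_0=0$. Put $d(z)=\dist(z,\C^n\setminus\Omega)$ and $B(t)=B(0,t)$, and fix an integer $m>s+\epsilon$. We first choose coordinates in which every axis points into $\Omega$.

\begin{lem}\label{coord}
There are a complex basis $\nu_1,\dots,\nu_n$ of unit vectors and $c_0,\tau\in(0,1)$ such that, for $z\in B(8\tau)$, $0<t<\tau$ and all $j$:
\begin{enumerate}[\normalfont(i)]
\item if $z\in\overline\Omega$, then $d(z+t\nu_j)\ge c_0t$;
\item if $z\in\Omega$ and $d(z)\le c_0t$, then $\dist(z-t\nu_j,\Omega)\ge c_0t$.
\end{enumerate}
\end{lem}

\begin{proof}
Near $0$ we have $\Omega=\{\rho<0\}$, where $-\rho$ is the height above a Lipschitz graph. Let $M\ge1$ be a Lipschitz constant of $\rho$. If a unit vector $\nu$ is within $1/(2M)$ of the upward vertical, then $\rho(z+t\nu)\le\rho(z)-t/2$. These vectors span $\C^n$, so we can choose a basis among them. Take $c_0=1/(4M)$ and $\tau$ small. In case (i) we get $\rho(z+t\nu_j)\le-t/2$, and in case (ii) we get $\rho(z-t\nu_j)\ge t/4$. Both claims follow.
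\end{proof}

Define linear coordinates by $z=\sum\zeta_j(z)\nu_j$, and write $\partial^\gamma$ for holomorphic derivatives in $\zeta$. Lengths, balls and eigenvalues always refer to the original Euclidean metric.

\begin{lem}\label{uniform}
After shrinking $\tau$, there is a constant $C$ such that every $\alpha$ as in {\rm(G)} has a solution on $\Omega\cap B(8\tau)$ with $\|u\|_{(s+\epsilon)}\le C\|\alpha\|_{(s)}$.
\end{lem}

\begin{proof}
The forms $\alpha$ in (G) make up a Banach space $Z$. Let $Z_k$ be the Banach space of pairs $(\alpha,u)\in Z\times\Lambda^{s+\epsilon}_p$ with $\dbar u=\alpha$ in $\Omega\cap B(1/k)$. By (G), the images of the projections $Z_k\to Z$ cover $Z$. By Baire's theorem one image is not meager. That projection is then onto and open, by the open mapping theorem.
\end{proof}

\begin{lem}\label{mult}
We have $\|\chi u\|_{(s)}\le C\|\chi\|_{C^m}\|u\|_{(s)}$. Moreover, if $|h|\le\delta\le1$ and $|\nabla^i\chi|\le\delta^{-i}$ for $0\le i\le m$, then
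\[
\|\chi\,\Delta^m_hu\|_{(s)}\le C\delta^\epsilon\|u\|_{(s+\epsilon)}.
\]
\end{lem}

\begin{proof}
Both claims are immediate if $s=0$. Let $s>0$ and $s_i=\min(i,s)$. The hypothesis on $\chi$ gives $|\Delta_y^i\chi|\le C(|y|/\delta)^{s_i}$. From the identity
\[
\Delta_y^m(\chi g)(z)=\sum_{i=0}^m\binom mi\Delta_y^i\chi(z)\,\Delta_y^{m-i}g(z+iy)
\]
we obtain
\begin{equation}\label{leib}
\|\chi g\|_{(s)}\le C\sum_{i=0}^m\delta^{-s_i}\|g\|_{(s-s_i)}.
\end{equation}
With $\delta=1$ this gives the first claim. For $g=\Delta_h^mu$ we have
\[
\|g\|_{(0)}\le\delta^{s+\epsilon}\|u\|_{(s+\epsilon)},\qquad
\|\Delta_y^mg\|_{(0)}\le2^m\min(\delta,|y|)^{s+\epsilon}\|u\|_{(s+\epsilon)}.
\]
Hence $\|g\|_{(s-s_i)}\le C\delta^{\epsilon+s_i}\|u\|_{(s+\epsilon)}$, and \eqref{leib} gives the second claim.
\end{proof}

For a real $C^2$ function $\lambda$, let $S_q(\lambda)$ be the sum of the $q$ smallest eigenvalues of its complex Hessian. This is the least trace of the Hessian on a complex $q$-plane. Therefore $S_q$ is superadditive, and $S_q(\Theta\circ\lambda)\ge\Theta'(\lambda)S_q(\lambda)$ when $\Theta$ is smooth, convex and nondecreasing.

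We use three standard facts about a bounded pseudoconvex open set $D$. Their constants depend only on $n$ and an upper bound for the diameter of $D$.

\begin{enumerate}[\normalfont(A)]
\item (H\"ormander \cite{H1}.) Every closed $(0,k)$-form $g\in L^2(D)$, $k\ge1$, equals $\dbar u$ with $\|u\|\le C\|g\|$. By interior ellipticity, the solution of least norm is smooth if $g$ is. If $k=1$ and $\varphi-c|z|^2$ is plurisubharmonic for some $c>0$, there is a solution with $\int|u|^2e^{-\varphi}\le Cc^{-1}\int|g|^2e^{-\varphi}$.
\item (Ohsawa--Takegoshi \cite{OT}.) An $L^2$ holomorphic function on the intersection of $D$ with a complex line extends holomorphically to $D$, with $L^2$ norm multiplied by at most $C$.
\item (See \cite[\S2]{BS}.) If $bD$ is smooth, $\lambda\in C^2(\overline D)$, $0\le\lambda\le1$ and $S_q(\lambda)\ge0$, then all $(0,q)$-forms $u\in\Dom(\dbar)\cap\Dom(\dbar^*)$ satisfy
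\[
\int_DS_q(\lambda)|u|^2\le C\bigl(\|\dbar u\|^2+\|\dbar^*u\|^2\bigr).
\]
\end{enumerate}

\section{The construction of a small holomorphic function with a prescribed jet}\label{sec3}

Let $A\ge1$ be a constant, to be fixed in Section \ref{sec4}. For small $\delta>0$ put
\begin{equation}\label{param}
N=\lceil\log(1/\delta)\rceil,\qquad r=N^A\delta^\epsilon,\qquad R=N^Ar=N^{2A}\delta^\epsilon.
\end{equation}
How small $\delta$ must be may depend on $A$. In particular we assume $N\delta\le r\le R\le\tau$. Until $A$ is fixed, all constants $C$ are independent of $A$, of $\delta$, and of the point $a$ below. We write
\[
X\preceq Y\quad\text{if}\quad X\le N^{CN}Y
\]
for such a constant $C$. Since $1/\delta\le e^N$, this notation absorbs fixed powers of $1/\delta$ and $1/r$. We chain it only a bounded number of times.

Fix a point $a\in\Omega\cap B(\tau)$ with $d(a)\le1000\delta$, and a set $I\subset\{1,\dots,n\}$ with $q$ elements. For a multi-index $\beta$ supported in $I$, let
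\[
\Gamma(I,\beta)=\{\gamma\in\mathbb Z_{\ge0}^n:\ |\gamma|\le|\beta|,\ \ \gamma_i\le\beta_i\text{ for all }i\in I\}.
\]
This set is \emph{lower}: if it contains $\gamma$, it contains every $\gamma'\le\gamma$. The aim of this section is the following theorem.

\begin{thm}\label{jet}
Let $\beta_i=N-1$ for $i\in I$ and $\beta_i=0$ otherwise. There is a holomorphic function $G$ on $\Omega$ such that $\partial^\beta G(a)=\beta!$, $\partial^\gamma G(a)=0$ for all other $\gamma\in\Gamma(I,\beta)$, and
\[
\Bigl(\int_\Omega|G|^2e^{-|z-a|^2/R^2}\Bigr)^{1/2}\preceq N^{-AN}R^{qN}.
\]
\end{thm}

After renumbering, $I=\{1,\dots,q\}$. Put
\[
x=\bigl(\zeta_1(z-a),\dots,\zeta_q(z-a)\bigr),\quad P=(x_1\cdots x_q)^{N-1},\quad h=\delta\nu_n,\quad L=\Delta_h^m.
\]
Since $q<n$, translation by $h$ leaves $x$ unchanged. So $L$ commutes with multiplication by functions and forms of $x$.

We use the Koszul complex of $x_1^N,\dots,x_q^N$, as in \cite{H2,An}. Adjoin generators $e_1,\dots,e_q$ to the exterior algebra of $(0,k)$-forms, with $\dbar e_j=0$. Let $\iota$ be the antiderivation that annihilates functions and the $d\bar z_k$ and satisfies $\iota e_j=x_j^N$. Then $\iota^2=0$ and $\iota\dbar=-\dbar\iota$. For $x\ne0$ set
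\[
b=\frac{\sum_j\bar x_j^Ne_j}{\sum_j|x_j|^{2N}},\qquad U_i=b\wedge(\dbar b)^{i-1}.
\]
Since $\iota b=1$ and $\iota\dbar b=0$, we have
\begin{equation}\label{kos}
\iota U_1=1,\qquad \dbar U_i=(\dbar b)^i=\iota U_{i+1},\qquad U_{q+1}=0.
\end{equation}
The coefficients of $PU_i$ are homogeneous in $x$ of degree $(q-i)N-(q+i-1)$. On $|x|=1$ we have $\sum|x_j|^{2N}\ge q^{-N}$, so there these coefficients and their derivatives of order at most $m$ are bounded by $C^N$. Write
\[
PU_q=\omega\wedge e_1\wedge\dots\wedge e_q .
\]
Then $\omega$ is a $\dbar$-closed $(0,q-1)$-form on $\{x\neq0\}$, with coefficients homogeneous of degree $1-2q$. For $q=1$ it is $1/x_1$.

\begin{lem}\label{start}
There is a holomorphic function $f_0$ on $\Omega$ with $\|f_0\|_{L^2(\Omega)}\preceq1$ and $L^Nf_0(a+2h)=1$.
\end{lem}

\begin{proof}
Let $t_0=1000/c_0$. By Lemma \ref{coord}(ii), $\dist(a-t_0h,\Omega)\ge\delta$. Hence the function $a+th\mapsto1/(t+t_0)$ is holomorphic and bounded by $1$ on $\Omega\cap(a+\C h)$. By (B) it has an extension $g$ with $\|g\|_{L^2(\Omega)}\le C$. The points $a+jh$, $0\le j\le mN+2$, lie in $\Omega$, and
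\[
|L^Ng(a+2h)|=\frac{(mN)!}{\prod_{j=0}^{mN}(t_0+2+j)}\ge N^{-CN}.
\]
Divide $g$ by $L^Ng(a+2h)$.
\end{proof}

Define $f(z)=L^Nf_0(z+2h)$ on $\Omega\cap B(3\tau)$. This function is holomorphic and $f(a)=1$. Lemma \ref{coord}(i) and the mean value inequality give $|f|\preceq1$. The next proposition is the only place where the gain is used.

\begin{prop}\label{iter}
There is a smooth $(0,q-1)$-form $v$ on $\Omega\cap B(3\tau)$ such that
\[
v=f\omega\ \text{ where }|x|\ge r,\qquad |v|\preceq1,\qquad|\dbar v|\preceq N^{-AN}.
\]
\end{prop}

\begin{proof}
\emph{Step 1: cutoffs and initial data.} Put
\[
r_j=\frac r4\Bigl(1+\frac j{N+1}\Bigr),\qquad B_j=B\bigl((6-j/N)\tau\bigr).
\]
For $0\le j\le N$ choose a smooth function $\chi_j$ of $x$ which is $0$ for $|x|\le r_j$ and $1$ for $|x|\ge r_{j+1}$, with
\[
|\nabla^i\chi_j|\le C(N/r)^i\le C\delta^{-i}\qquad(0\le i\le m+1).
\]
For $0\le j<N$ choose $\theta_j\in C_c^\infty(B_j)$ equal to $1$ on the $\tau/(2N)$-neighborhood of $B_{j+1}$, with $\|\theta_j\|_{C^{m+1}}\le N^C$. We may assume $mN\delta<\tau/2$.

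The function $f_0(\cdot+h)$ is holomorphic on the $c_0\delta$-neighborhood of $\Omega\cap B(7\tau)$. Cut it off inside the $c_0\delta/2$-neighborhood. By Cauchy's estimates we get $f_1\in C_c^\infty(B(8\tau))$, equal to $f_0(\cdot+h)$ on $\Omega\cap B(7\tau)$, with $\|f_1\|_{C^m}\preceq1$. Put
\[
v_0=\chi_0f_1\omega,\qquad\alpha_0=f_1\,\dbar\chi_0\wedge\omega .
\]
These forms are smooth, are supported in $B(8\tau)$, and have $C^m$ norms $\preceq1$.

\emph{Step 2: iteration.} We construct forms $v_j,\alpha_j\in\Lambda^s_p$, $0\le j\le N$, such that
\begin{equation}\label{ind}
\dbar v_j=\alpha_j\ \text{ in }\Omega\cap B_j,\qquad\alpha_j=0\ \text{ where }|x|\ge r_{j+1}.
\end{equation}
Let $M_j=\|v_j\|_{(s)}+\|\alpha_j\|_{(s)}$. For $j=0$, \eqref{ind} holds and $M_0\preceq1$.

Suppose that \eqref{ind} holds for some $j<N$. The form $\theta_j\alpha_j+\dbar\theta_j\wedge v_j$ equals $\dbar(\theta_jv_j)$ in $\Omega$, so it is closed there. Lemmas \ref{uniform} and \ref{mult} give $u_j$ with
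\[
\dbar u_j=\theta_j\alpha_j+\dbar\theta_j\wedge v_j\ \text{ in }\Omega\cap B(8\tau),\qquad\|u_j\|_{(s+\epsilon)}\le N^CM_j.
\]
If $z\in\Omega\cap B_{j+1}$, then $z,z+h,\dots,z+mh$ lie in $\Omega$ and $\theta_j=1$ near them. Hence $\dbar Lu_j=L\alpha_j$ in $\Omega\cap B_{j+1}$. Define
\[
v_{j+1}=\chi_{j+1}Lu_j,\qquad\alpha_{j+1}=\dbar\chi_{j+1}\wedge Lu_j,\qquad\sigma_j=(1-\chi_{j+1})Lu_j.
\]
Since $\chi_{j+1}L\alpha_j=L(\chi_{j+1}\alpha_j)=0$, we obtain \eqref{ind} for $j+1$, and also
\begin{equation}\label{tel}
\dbar\sigma_j=L\alpha_j-\alpha_{j+1}\quad\text{in }\Omega\cap B_{j+1}.
\end{equation}
Apply Lemma \ref{mult} to $\chi_{j+1}$ and to the coefficients of $(r/N)\dbar\chi_{j+1}$. With $C$ independent of $j$, this gives
\[
M_{j+1}\le N^C\delta^\epsilon r^{-1}M_j=N^{C-A}M_j.
\]
Thus $M_j\le N^{(C-A)j}M_0$. It follows that $\max_jM_j\preceq1$ and $M_N\preceq N^{-AN}$.

Let $\sigma=\sum_{j=0}^{N-1}L^{N-1-j}\sigma_j$ and $g=L^N\alpha_0$. Both vanish where $|x|\ge r/2$. The operator $L$ has norm at most $2^m$ on $L^p$ and on $L^\infty$, so $\|\sigma\|_{(0)}\preceq1$ and $|g|+|L^Nv_0|\preceq1$. Summing \eqref{tel}, we find
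\begin{equation}\label{sum}
\dbar\sigma=g-\alpha_N,\qquad \dbar L^Nv_0=g\qquad\text{in }\Omega\cap B(4\tau).
\end{equation}

\emph{Step 3: smoothing.} Let $\vartheta$ be the formal adjoint of $\dbar$. The operator $\Box=\dbar\vartheta+\vartheta\dbar$ acts on coefficients as a constant multiple of the Laplacian. Cut off its fundamental solution at scale $\delta$ to get a kernel $\mathcal E$ supported in $B(c_0\delta/2)$, with $\|\nabla\mathcal E\|_{L^1}\le C$. Then $\Box\mathcal E$ is the Dirac mass minus a function $\kappa\in C_c^\infty(B(c_0\delta/2))$ with $|\kappa|\le C\delta^{-2n}$. Put
\[
\tilde v=L^Nv_0-\kappa*\sigma-\vartheta(\mathcal E*g).
\]
This form is smooth and $|\tilde v|\preceq1$. Since $r\ge N\delta$, its last two terms vanish where $|x|\ge r$, and there $\tilde v=(L^Nf_1)\omega$.

Suppose that $B(z,c_0\delta)\subset\Omega\cap B(4\tau)$. As $g$ is closed on this ball, $\dbar\vartheta(\mathcal E*g)=g-\kappa*g$ near $z$. By \eqref{sum}, near $z$,
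\[
\dbar\tilde v=g-\kappa*(g-\alpha_N)-(g-\kappa*g)=\kappa*\alpha_N .
\]
So $|\dbar\tilde v(z)|\le C\delta^{-2n}M_N\preceq N^{-AN}$. By Lemma \ref{coord}(i) this applies at $z+h$ for every $z\in\Omega\cap B(3\tau)$. Hence $v=\tilde v(\cdot+h)$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{jet}]
We first work on the pseudoconvex open set $\Omega'=\Omega\cap B(a,R)$. Let $\chi$ be a cutoff function of $x$ which is $0$ for $|x|\le r$ and $1$ for $|x|\ge2r$, with $|\nabla\chi|\le C/r$. Define
\[
W_i=\chi PfU_i\quad(1\le i<q),\qquad W_q=v\wedge e_1\wedge\dots\wedge e_q,\qquad W_{q+1}=0,
\]
\[
\Phi_0=Pf-\iota W_1,\qquad\Phi_i=\dbar W_i-\iota W_{i+1}\quad(1\le i\le q).
\]
Where $|x|>2r$ we have $W_i=PfU_i$ for all $i$, so every $\Phi_i$ vanishes there by \eqref{kos}. Where $|x|\le2r$, homogeneity and Proposition \ref{iter} give
\[
|Pf|\preceq r^{qN},\qquad|W_i|\preceq r^{(q-i)N}\ \ (i\le q),\qquad|\dbar W_i|\preceq r^{(q-i)N}\ \ (i<q),
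\]
and $|x_j^N|\preceq r^N$. Thus $|\Phi_i|\preceq r^{(q-i)N}$ for $i<q$. Also $|\Phi_q|\le C|\dbar v|\preceq N^{-AN}$. Since $r=N^{-A}R$, we conclude that
\[
|\Phi_i|\preceq N^{-AN}R^{(q-i)N}\quad\text{on }\Omega',\qquad0\le i\le q.
\]

Put $Y_i=0$ for $i>q$. For $i=q,q-1,\dots,1$ we use (A), coefficientwise in the $e_j$, to find a smooth $(0,i-1)$-form $Y_i$ of degree $i$ in the $e_j$ with
\[
\dbar Y_i=\Phi_i+\iota Y_{i+1}\quad\text{in }\Omega'.
\]
This equation can be rewritten as
\begin{equation}\label{desc}
\dbar(W_i-Y_i)=\iota(W_{i+1}-Y_{i+1}).
\end{equation}
The form $\Phi_i+\iota Y_{i+1}$ is indeed closed. For $i=q$ it is $\dbar W_q$. For $i<q$ its $\dbar$ is $\iota\dbar(W_{i+1}-Y_{i+1})$, which vanishes by \eqref{desc} for $i+1$ and $\iota^2=0$. Since $|x_j^N|\preceq R^N$ on $\Omega'$, we get in these $q$ steps
\[
\|Y_i\|_{L^2(\Omega')}\preceq N^{-AN}R^{(q-i)N}.
\]
Let
\[
F=\Phi_0+\iota Y_1=Pf-\iota(W_1-Y_1).
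\]
By \eqref{desc} and $\iota^2=0$, $F$ is holomorphic. Also $\|F\|_{L^2(\Omega')}\preceq N^{-AN}R^{qN}$. The difference $F-Pf$ is a combination of $x_1^N,\dots,x_q^N$ with smooth coefficients. Hence $\partial^\gamma F(a)=\partial^\gamma(Pf)(a)$ for $\gamma\in\Gamma(I,\beta)$. The only $\gamma\ge\beta$ in this set is $\beta$, and $f(a)=1$. So $F$ has the derivatives required of $G$.

It remains to pass from $\Omega'$ to $\Omega$. Choose a cutoff function $\theta\in C_c^\infty(B(a,R))$ equal to $1$ on $B(a,R/2)$, with $|\nabla\theta|\le C/R$. Put
\[
t=|z-a|^2/R^2,\qquad\varphi=t/2+(n+qN)\log t .
\]
Then $\varphi-|z|^2/(2R^2)$ is plurisubharmonic, $e^{-\varphi}\preceq1$ on the support of $\dbar\theta$, and $e^{-t}\preceq e^{-\varphi}$ everywhere. By (A) there is $F'$ on $\Omega$ with $\dbar F'=F\dbar\theta$ and
\[
\int_\Omega|F'|^2e^{-\varphi}\preceq\|F\|^2_{L^2(\Omega')}.
\]
The function $F'$ is holomorphic near $a$. Since the integral is finite, it vanishes at $a$ to order greater than $qN$. Take $G=\theta F-F'$.
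\end{proof}

\section{The construction of bounded weights with large Hessian near the boundary}\label{sec4}

Let $\mathcal H$ be the Hilbert space of holomorphic functions in $L^2(\Omega,e^{-|z|^2/R^2})$. For $z\in\Omega$ define $\ell_\gamma(z)\in\mathcal H^*$ by $\ell_\gamma(z)g=\partial^\gamma g(z)$. These functionals depend holomorphically on $z$. They are linearly independent because $\mathcal H$ contains the polynomials. For a finite lower set $\Gamma$, let $J_\Gamma(z)$ be the span of the $\ell_\gamma(z)$ with $\gamma\in\Gamma$, and put
\[
\psi_\Gamma(z)=\log\det\bigl(\langle\ell_\gamma(z),\ell_{\gamma'}(z)\rangle\bigr)_{\gamma,\gamma'\in\Gamma}.
\]
The following lemma is the classical curvature formula for a holomorphic subbundle of a trivial bundle. We write $\partial_X$ for the holomorphic derivative in the direction $X\in\C^n$.

\begin{lem}\label{curv}
The function $\psi_\Gamma$ is smooth and plurisubharmonic. Let $a\in\Omega$, and let $\Pi$ be the orthogonal projection onto $J_\Gamma(a)^\perp$. For all constants $c_\gamma$,
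\[
\Bigl\|\Pi\sum_{\gamma\in\Gamma}c_\gamma\partial_X\ell_\gamma(a)\Bigr\|^2\le\partial_X\dbar_X\psi_\Gamma(a)\,\Bigl\|\sum_{\gamma\in\Gamma}c_\gamma\ell_\gamma(a)\Bigr\|^2 .
\]
\end{lem}

\begin{proof}
Replace the $\ell_\gamma$ by constant linear combinations $\xi_k$ which are orthonormal at $a$. This changes $\psi_\Gamma$ by a constant. Differentiation at $a$ gives
\[
\partial_X\dbar_X\psi_\Gamma=\sum_k\|\partial_X\xi_k\|^2-\sum_{k,l}|\langle\partial_X\xi_k,\xi_l\rangle|^2=\sum_k\|\Pi\partial_X\xi_k\|^2.
\]
The inequality now follows from the Cauchy--Schwarz inequality.
\end{proof}

Define
\[
\psi=\sum_{I,\beta}\psi_{\Gamma(I,\beta)},\qquad k_0=\sum_{I,\beta}\#\Gamma(I,\beta).
\]
The sums run over all sets $I$ with $q$ elements and all $\beta$ supported in $I$ with $0\le\beta_i\le N-1$.

For $a\in\Omega$ let $\mathcal H_a$ be the space of holomorphic functions in $L^2(\Omega,e^{-|z-a|^2/R^2})$. Multiplication by
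\[
E_a(z)=\exp\bigl((\langle z,a\rangle-|a|^2/2)/R^2\bigr)
\]
is an isometry of $\mathcal H_a$ onto $\mathcal H$. If $d(a)\ge c_0\delta$, then Cauchy's estimates on $B(a,c_0\delta)$ give
\begin{equation}\label{cauchy}
|\partial^\gamma g(a)|\le\gamma!\,(C/\delta)^{|\gamma|+n}\|g\|_{\mathcal H_a}.
\end{equation}

\begin{lem}\label{size}
There is a constant $C_1\ge1$, independent of $A$, such that $k_0\le N^{C_1}$ and
\[
\bigl|\psi(a)-k_0|a|^2/R^2\bigr|\le N^{C_1}\qquad\text{whenever }d(a)\ge c_0\delta.
\]
\end{lem}

\begin{proof}
There are $\binom nqN^q$ pairs $(I,\beta)$, and each $\Gamma=\Gamma(I,\beta)$ has at most $(qN)^n$ elements. Since $\Gamma$ is lower, Leibniz's rule expresses the vector $(\partial^\gamma(E_ag)(a))_{\gamma\in\Gamma}$ through $(\partial^\gamma g(a))_{\gamma\in\Gamma}$ by a triangular matrix with diagonal entries $E_a(a)$. As $|E_a(a)|^2=e^{|a|^2/R^2}$, it follows that
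\[
\psi_\Gamma(a)-(\#\Gamma)|a|^2/R^2=\log\det\mathcal G,
\]
where $\mathcal G$ is the Gram matrix of the functionals $g\mapsto\partial^\gamma g(a)$, $\gamma\in\Gamma$, on $\mathcal H_a$.

By \eqref{cauchy}, the eigenvalues of $\mathcal G$ are at most $e^{CN^2}$. The monomials $\zeta(z-a)^\gamma$, $\gamma\in\Gamma$, have norm at most $C^N$ in $\mathcal H_a$. Testing on them shows that the functional $g\mapsto\sum c_\gamma\partial^\gamma g(a)$ has norm at least $C^{-N}\max|c_\gamma|$. So the eigenvalues are at least $e^{-CN}$. Hence $|\log\det\mathcal G|\le CN^2\,\#\Gamma$, and we sum over $(I,\beta)$.
\end{proof}

\begin{prop}\label{hess}
The constant $A$ can be chosen so that, for all small $\delta$, the function
\[
\phi_\delta=N^{-C_1}\bigl(\psi-k_0|z|^2/R^2\bigr)
\]
satisfies $S_q(\phi_\delta)(a)\ge R^{-2}$ at every $a\in B(\tau)$ with $c_0\delta\le d(a)\le1000\delta$.
\end{prop}

\begin{proof}
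Let $\mu^2$, with $\mu\ge0$, be the $q$-th smallest eigenvalue of the complex Hessian of $\psi$ at $a$. There is a complex $q$-plane $\Sigma$ on which $\partial_X\dbar_X\psi(a)\le\mu^2|X|^2$. The same bound holds for each summand $\psi_{\Gamma(I,\beta)}$, since all of them are plurisubharmonic.

Write a basis of $\Sigma$ in the coordinates $\zeta$, and let $I$ index a $q\times q$ minor of largest modulus. By Cramer's rule, $\Sigma$ has a basis
\[
X_i=\nu_i+\sum_{j\notin I}a_{ij}\nu_j\quad(i\in I),\qquad|a_{ij}|\le1.
\]
In particular $|X_i|\le n$. We claim that for each $\beta$ supported in $I$ with entries at most $N-1$ there is a functional
\begin{equation}\label{xi}
\xi_\beta=\sum_{\gamma\in\Gamma(I,\beta)}c_\gamma\ell_\gamma(a)\quad\text{with}\quad c_\beta=1,\qquad\|\xi_\beta\|\le(n\mu)^{|\beta|}\|\ell_0(a)\|.
\end{equation}

Start with $\xi_0=\ell_0(a)$. Let $1_j$ denote the $j$-th unit multi-index. Suppose that $\xi_\beta$ is given, $i\in I$, and $\beta_i<N-1$. With $\Pi$ the projection onto $J_{\Gamma(I,\beta)}(a)^\perp$, define
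\[
\xi_{\beta+1_i}=\Pi\sum_\gamma c_\gamma\partial_{X_i}\ell_\gamma(a)
=\Pi\sum_\gamma c_\gamma\Bigl(\ell_{\gamma+1_i}(a)+\sum_{j\notin I}a_{ij}\ell_{\gamma+1_j}(a)\Bigr).
\]
All indices in the last sum belong to $\Gamma(I,\beta+1_i)$. The coefficient of $\ell_{\beta+1_i}(a)$ is $1$, because $\gamma+1_j$ is not supported in $I$ when $j\notin I$. The projection $\Pi$ subtracts an element of $J_{\Gamma(I,\beta)}(a)$, which affects neither property. Lemma \ref{curv} gives $\|\xi_{\beta+1_i}\|\le n\mu\|\xi_\beta\|$. This proves \eqref{xi}.

Now take $\beta$ and $G$ from Theorem \ref{jet}, for this $a$ and $I$. By Leibniz's rule, $\xi_\beta(E_aG)=\beta!\,E_a(a)$. By \eqref{cauchy}, $\|\ell_0(a)\|\preceq|E_a(a)|$. Therefore
\[
1\le\frac{\|\xi_\beta\|\,\|G\|_{\mathcal H_a}}{|E_a(a)|}\preceq\mu^{q(N-1)}N^{-AN}R^{qN}\le(\mu R)^{q(N-1)}N^{-AN}.
\]
That is, $(\mu R)^{q(N-1)}\ge N^{(A-C_2)N}$ for a constant $C_2\ge0$ independent of $A$.

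Fix $A=C_2+qC_1$. Then $\mu R\ge N^{C_1}$. Since $\psi$ is plurisubharmonic, $S_q(\psi)(a)\ge\mu^2$. Hence, for small $\delta$,
\[
S_q(\phi_\delta)(a)\ge N^{-C_1}\bigl(N^{2C_1}-qN^{C_1}\bigr)R^{-2}\ge R^{-2}.\qedhere
\]
\end{proof}

From now on $A$ has this value. Put $U=B(\tau/2)$ and $D=\Omega\cap U$.

\begin{thm}\label{weights}
There is $c>0$ such that for every small $\delta$ there is $\lambda_\delta\in C^\infty(D)$ with
\[
0\le\lambda_\delta\le1,\qquad S_q(\lambda_\delta)\ge0\ \text{ on }D,\qquad S_q(\lambda_\delta)\ge cR^{-2}\ \text{ on }D\cap\{d\le\delta\}.
\]
\end{thm}

\begin{proof}
Let $g$ be the convolution of $-\log d$ with a smooth probability density supported in $B(c_0\delta/2)$. Since $\Omega$ is pseudoconvex, $g$ is smooth and plurisubharmonic on $\{d>c_0\delta/2\}$. On $\{d\ge c_0\delta\}$ we have $|g+\log d|\le1$, and $|\phi_\delta|\le1$ by Lemma \ref{size}.

For $z\in D$ the point $z'=z+\delta\nu_1$ lies in $B(\tau)$ and satisfies $d(z')\ge c_0\delta$. Put
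\[
\Psi(z)=g(z')+\log\delta+\phi_\delta(z').
\]
Then $|\Psi(z)-\log(\delta/d(z'))|\le2$. Consequently $\Psi\le2-\log c_0$ on $D$, and $\Psi(z)\ge-3$ if $d(z)\le\delta$. If $\Psi(z)\ge-4$, then $d(z')\le e^6\delta<1000\delta$, and Proposition \ref{hess} gives $S_q(\Psi)(z)\ge R^{-2}$.

Choose a smooth convex nondecreasing function $\Theta$ which vanishes on $(-\infty,-4]$ and satisfies $\Theta'(-3)>0$ and $\Theta(2-\log c_0)=1$. Then $\lambda_\delta=\Theta\circ\Psi$ has the stated properties, with $c=\Theta'(-3)$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec5}

\begin{proof}[Proof of {\rm(i)}]
Let $u$ be as in the statement, and let $\delta$ be small. Write $Q=\|\dbar u\|+\|\dbar^*u\|$, and let $u_\delta$ be the product of $u$ with the indicator function of $\{d\le\delta\}$. We first show that
\begin{equation}\label{collar}
\|u_\delta\|\le CRQ.
\end{equation}
Exhaust $D$ by smoothly bounded pseudoconvex open sets $D_j\Subset D$, with $\dbar$-Neumann operators $\mathcal N_j$. On $D_j$ put $v_j=\dbar^*\mathcal N_ju_\delta$ and $v_j'=\dbar\mathcal N_ju_\delta$. By (C) and Theorem \ref{weights},
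\[
\|v_j\|^2+\|v_j'\|^2=(u_\delta,\mathcal N_ju_\delta)_{D_j}\le CR\,\|u_\delta\|\bigl(\|v_j\|^2+\|v_j'\|^2\bigr)^{1/2}.
\]
So $\|v_j\|+\|v_j'\|\le CR\|u_\delta\|$. The decomposition $u_\delta=\dbar v_j+\dbar^*v_j'$ on $D_j$ is orthogonal. Hence $\|\dbar v_j\|\le\|u_\delta\|$, and
\[
\|u_\delta\|^2_{L^2(D_j)}=(u,u_\delta)_{D_j}=(u,\dbar v_j)_{D_j}+(\dbar u,v_j')_{D_j}.
\]
Along a subsequence, the zero extensions of $v_j$ and $\dbar v_j$ converge weakly in $L^2(D)$ to forms $v$ and $\dbar v$, with $\|v\|\le CR\|u_\delta\|$. Take $\theta\in C_c^\infty(U)$ with $0\le\theta\le1$ and $\theta=1$ near the support of $u$. Then $\theta v\in\Dom(\dbar)$ on $\Omega$, and
\[
(u,\dbar v)_D=(u,\dbar(\theta v))_\Omega=(\dbar^*u,\theta v)_\Omega .
\]
Letting $j\to\infty$ gives $\|u_\delta\|^2\le CRQ\|u_\delta\|$, which proves \eqref{collar}.

Now let $|y|=\delta$. Choose $\chi\in C_c^\infty(\Omega)$ with $0\le\chi\le1$, $\chi=1$ on $\{d\ge\delta\}$ and $|\nabla\chi|\le C/\delta$. The form $\chi u$ has compact support in $\Omega$, so Plancherel's theorem gives
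\[
\|\nabla(\chi u)\|\le C\bigl(\|\dbar(\chi u)\|+\|\vartheta(\chi u)\|\bigr)\le C\bigl(Q+\delta^{-1}\|u_\delta\|\bigr).
\]
Therefore
\[
\|\Delta_yu\|\le\delta\|\nabla(\chi u)\|+2\|(1-\chi)u\|\le C\bigl(\delta Q+\|u_\delta\|\bigr)\le CRQ.
\]
By \eqref{param} this is \eqref{logsub}, with $K=2A$, for small $|y|$. For the remaining $y$ use $\|\Delta_yu\|\le2\|u\|$. Finally, for $0<\epsilon'<\epsilon$,
\[
\|u\|^2_{H^{\epsilon'}(\C^n)}\le C_{\epsilon'}\Bigl(\|u\|^2+\int_{|y|<1/2}\frac{\|\Delta_yu\|^2}{|y|^{2n+2\epsilon'}}\,dy\Bigr),
\]
and \eqref{logsub} yields the subelliptic estimate of order $\epsilon'$.
\end{proof}

\begin{proof}[Proof of {\rm(ii)}]
We may take $C_0>0$. Suppose that $\epsilon\eta>1$. Let $j$ be large, and put
\[
\delta=4C_0t_j^\eta/c_0,\qquad V=V_j+\tfrac\delta2\nu_1,\qquad a=z_j+\tfrac\delta2\nu_1.
\]
Every point of $V_j$ is within $c_0\delta/4$ of a boundary point. Lemma \ref{coord}(i), applied to that boundary point, shows that $V\subset D\cap\{d\le\delta\}$. By \eqref{param}, $R/t_j\to0$ as $j\to\infty$. So for large $j$ the function
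\[
\phi=\lambda_\delta-8|z-a|^2/t_j^2
\]
satisfies $S_q(\phi)\ge cR^{-2}-8qt_j^{-2}>0$ on $V$. Also $\phi(a)\ge0$, and $\phi\le-1$ where $|z-a|\ge t_j/2$.

Let $\Theta$ be smooth and convex, with $\Theta=0$ on $(-\infty,-1]$ and $\Theta'>0$ on $(-1,\infty)$. The support of $\Theta\circ\phi$ meets $V$ in a compact set. By Stokes' theorem for analytic sets,
\[
\int_Vi\partial\dbar(\Theta\circ\phi)\wedge\bigl(i\partial\dbar|z|^2\bigr)^{q-1}=0.
\]
At a regular point of $V$, the integrand is a positive multiple of the trace of the complex Hessian of $\Theta\circ\phi$ on the tangent space. This trace is at least $\Theta'(\phi)S_q(\phi)$, which is nonnegative on $V$ and positive near $a$. So the integral is positive, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
Let $V$ be a $q$-dimensional component of the variety. Apply Theorem \ref{main}(ii) with $z_j=w_0$, $t_j=1/j$ and $V_j=V\cap B(w_0,1/j)$, for large $j$. If $\gamma$ is a nonconstant curve with $\ord(\rho\circ\gamma)\ge\eta\ord(\gamma-w_0)$, then its image is a one-dimensional germ on which $|\rho(z)|\le C|z-w_0|^\eta$. This gives the last assertion.
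\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
By Theorem \ref{main}(i), the first supremum is at most the second. Conversely, suppose that \eqref{sub} holds at $w_0$. Then for every closed $(0,q)$-form $\alpha\in L^2(\Omega)$, the canonical solution of $\dbar u=\alpha$ belongs to $H^\epsilon$ near $w_0$ \cite[Theorem 1.13]{K}. After multiplication by a cutoff function it extends to an element of $H^\epsilon(\C^n)\subset\Lambda^\epsilon_2$. Thus (G) holds with $p=2$ and $s=0$.
\end{proof}

\end{document}
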